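\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\swapnumbers \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjec}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\cC{{\mathcal C}}
\def\cA{{\mathcal A}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The Hilbert-Smith conjecture]{On the Hilbert-Smith conjecture for cohomology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The transformation group version of Hilbert's fifth problem is the following statement.

\begin{conjec}[Hilbert-Smith Conjecture]
A locally compact group that acts effectively on a connected manifold is a Lie group.
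\end{conjec}

Its critical case is the group $A_p$ of $p$-adic integers. The conjecture is classical in dimensions one and two~\cite{MZ}. It was proved in dimension three by Pardon~\cite{P} and for Lipschitz actions by Repov\v s and \v S\v cepin~\cite{RS}. Dranishnikov~\cite{D2} ruled out free $A_p$-actions on closed manifolds with finite dimensional orbit space, assuming his Injectivity Conjecture and the existence of a certain sequence of lens spaces. A recent preprint of OpenAI~\cite{O} proves the conjecture for topological manifolds of all dimensions.

The cohomological theory of transformation groups is set in a wider class of spaces, the generalized manifolds~\cite{Bo}, and so are the classical results on $p$-adic actions~\cite{Y},\cite{BRW}. For this class the closest result that we know is due to Mj~\cite{Mj}. It concerns uniformly quasisymmetric actions on compact metric cohomology manifolds, under hypotheses of Ahlfors regularity and on the Hausdorff dimension. In this paper we prove the conjecture for the whole class.

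\begin{thm}\label{main}
Every locally compact group that acts effectively on a connected cohomology manifold over $\Z$ is a Lie group. In particular, $A_p$ does not act effectively on such a space.
\end{thm}

Nothing is assumed about the stabilizers or the orbit space. The space itself need not be compact, orientable, metrizable, locally contractible, or of finite covering dimension.

\begin{cor}
The Hilbert-Smith Conjecture holds for

(1) connected ENR homology manifolds;

(2) images of connected manifolds under proper cell-like maps;

(3) boundaries of hyperbolic Poincar\'e duality groups of dimension $\ge2$.
\end{cor}

All these spaces are cohomology manifolds over $\Z$; see~\cite[V.16]{Br} and, for (3),~\cite{Be}. The manifold case of the conjecture covers a space $X$ when some product $X\times\R^k$ is a manifold. There is no such product for the nonresolvable spaces in (1)~\cite{Q},\cite{BFMW}, or for the infinite dimensional spaces in (2)~\cite{D1}.

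In fact, integrality is needed only at the prime 2 and only near one point. Let $\Z_{(2)}$ be the ring of fractions with odd denominators. Theorem~\ref{main} is a special case of the following.

\begin{thm}\label{general}
Let $X$ be a connected cohomology manifold over $\Q$ in which some nonempty open set is a cohomology manifold over $\Z_{(2)}$. Then every locally compact group that acts effectively on $X$ is a Lie group.
\end{thm}

The scheme of Section 5 and the averaging in Section 6 are taken from~\cite{O}: one splits a signature according to characters, uses Serre's theorem on odd spheres to show that the parts are equal, and obtains unbounded divisibility. The argument of~\cite{O} places the action in a Euclidean chart. It uses the chart to get a self-dual sheaf in a category generated by images of polyhedra, and to know that its signature is not zero. A cohomology manifold has no charts, and our work consists in replacing these two steps.

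In Section 3 we show that a proper map of an oriented cohomology $n$-manifold to $\R^n$ defines a finite Poincar\'e complex in the bounded category of Pedersen and Weibel, and hence an integer signature. In Section 4 we prove, by an adaptation of the classical Wu class argument, that a map of odd degree has odd signature. For ENR homology manifolds this corresponds to the fact that Quinn's index~\cite{Q} lies in $1+8\Z$. In Section 6 we use Thom spaces to produce maps of odd degree without assuming finite covering dimension. We do not use the results of~\cite{O} or the hypotheses of~\cite{D2}.

\section{Preliminaries}

\subsection{Cohomology manifolds}
Cohomology is \v Cech cohomology, and $X^+$ is the one-point compactification of $X$. Groups are Hausdorff, actions are continuous, and a Lie group may have any number of components.

Let $R$ be a subring of $\Q$. A locally compact Hausdorff space $X$ is a {\em cohomology $n$-manifold} ($n$-cm) over $R$ if it has finite cohomological dimension over $R$, is cohomologically locally connected over $R$, and its Borel-Moore local homology sheaves vanish except for the $n$th sheaf $\mathcal O$, which is locally constant with stalk $R$. An {\em orientation} is a trivialization of $\mathcal O$. We use the following standard facts~\cite[Ch.~I]{Bo},\cite[II.17, V.9, V.16]{Br}.

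\begin{itemize}
\item[(M1)] $X$ is locally connected and $H^q_c(X;R)=0$ for $q>n$. It is an $n$-cm over every larger subring of $\Q$. Open subsets of $X$, covering spaces of $X$, and total spaces of vector bundles over $X$ are cohomology manifolds over $R$.
\item[(M2)] If $V\subset V'$ are open and $V$ has compact closure in $V'$, then the image of $H^*_c(V;R)\to H^*_c(V';R)$ is finitely generated.
\item[(M3)] An orientation defines homomorphisms $\int:H^n_c(V;R)\to R$ compatible with inclusions of open sets. They are isomorphisms for connected nonempty $V$.
\end{itemize}

The {\em degree} of a proper map $f:X\to\R^n$, or of a pointed map $f:X^+\to S^n=(\R^n)^+$, is $\deg f=\int f^*u\in R$, where $u$ is the generator of $H^n_c(\R^n)$. We call the units of $\Z_{(2)}$ {\em odd}.

\subsection{Cochains}
We use finitely valued Alexander-Spanier cochains~\cite{Ma}. The support $|c|$ of a function $c:X^{q+1}\to\Z$ is the set of points that have no neighborhood $V$ with $c|_{V^{q+1}}=0$. The group $C^q_c(X)$ consists of the finitely valued functions with compact support, modulo those with empty support. It is free abelian, by a theorem of N\"obeling~\cite[Ch.~1]{Ma}. The complex $C_c(X;\Lambda)=C_c(X)\otimes\Lambda$ computes $H^*_c(X;\Lambda)$. For open $V\subset X$, the complex $C_c(V;\Lambda)$ is the subcomplex of cochains supported in $V$.

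Steenrod's formulas define products $\smile_i$ with $|a\smile_ib|\subset|a|\cap|b|$, and
\begin{equation}\label{sq0}
a\smile_qa=a\qquad\text{for }a\in C^q_c(X;\F_2).
\end{equation}
A finitely valued function $e$ on $X$, continuous or not, acts on cochains by $(ec)(x_0,\dots,x_q)=e(x_0)c(x_0,\dots,x_q)$.

Let $X$ be an oriented $n$-cm over $R$. In a complex of free $R$-modules the cocycles form a direct summand. Hence $\int$ extends to a functional on $C^n_c(X;R)$, and by (M1) any two extensions differ by a functional of the form $\lambda\circ\delta$. We need Poincar\'e duality in the following form.

\begin{itemize}
\item[(M4)] For open $V\subset X$ the map $a\mapsto\int a\smile(\cdot)$ is a quasi-isomorphism from $C_c(V;R)$ to the complex of functionals on $C_c(X;R)$ with compact support in $V$, shifted by $n$.
\end{itemize}

Indeed, $V\mapsto\Hom(C_c(V;R),R)$ is a complex of $c$-soft sheaves whose homology sheaves are the local homology sheaves. Our map sends the Alexander-Spanier resolution of $R$ to this complex and takes $1$ to the fundamental class, so it is a quasi-isomorphism of sheaves. Since the cohomological dimension is finite, it remains one on sections with compact support.

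\subsection{Bounded algebra}
Let $\Lambda$ be $\F_2$ or a subring of $\Q$, with the trivial involution, or $\C$ with complex conjugation. We give $\R^n$ the maximum norm. A {\em module over $\R^n$} is a $\Lambda$-module $M=\bigoplus_{v\in\Z^n}M_v$. Its dual is $M^\vee=\bigoplus_v\Hom(M_v,\Lambda)$. A homomorphism or a form is {\em bounded} if for some $r$ its $(v,w)$-components vanish whenever $|v-w|>r$. For cochain complexes over $\R^n$, all differentials, chain maps, homotopies, and forms are required to be bounded in each degree.

The modules with all $M_v$ finitely generated and free form the category $\cC_n(\Lambda)$ of~\cite{PW}. A complex is {\em finite} if it lies in $\cC_n(\Lambda)$ and has finitely many nonzero terms. It is {\em homotopy finite} if it is homotopy equivalent to a finite complex.

We use Ranicki's symmetric L-theory without connectivity conditions~\cite[\S\S1,3]{R2}, written for cochains. For a family $\theta=(\theta_i)_{i\ge0}$ of sesquilinear forms on a complex $C$ put $\theta_{-1}=0$ and, with the usual signs,
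\begin{equation}\label{d}
(d\theta)_i(x,y)=\pm\theta_i(\delta x,y)\pm\theta_i(x,\delta y)\pm\theta_{i-1}(x,y)\pm\overline{\theta_{i-1}(y,x)}.
\end{equation}
An $n$-dimensional {\em symmetric structure} is a family $\phi$ with $d\phi=0$ in which $\phi_i$ pairs degrees with sum $n+i$. Two structures are {\em homotopic} if they differ by some $d\theta$. We call $(C,\phi)$ a {\em Poincar\'e complex} if $C$ is homotopy finite and $\phi_0:C\to C^\vee[-n]$ is a homotopy equivalence.

Pulling $\phi$ back to a finite model gives a class in the cobordism group $L^n(\cC_n(\Lambda))$, which depends only on the homotopy type of $(C,\phi)$. This class is zero if and only if there are a finite complex $D$, a chain map $\iota:D\to C$, and a family $\theta$ with $d\theta=\iota^*\phi$ such that $\theta_0$ makes
\begin{equation}\label{null}
D\xrightarrow{\ \iota\ }C\xrightarrow{\ \iota^\vee\phi_0\ }D^\vee[-n]
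\end{equation}
a cofibration sequence. Since $\Lambda$ is a principal ideal domain, $L^0(\cC_0(\Lambda))$ is the Witt group $W(\Lambda)$ of nonsingular hermitian forms~\cite[\S4]{R1}. The signature identifies $W(\C)$ with $\Z$, and the rank identifies $W(\F_2)$ with $\Z/2$.

The next theorem is due to Pedersen-Weibel and Ranicki. Parts (2) and (3) are usually stated for quadratic L-groups~\cite[\S14]{R3},\cite{CP}, so we recall the proof in the symmetric case.

\begin{thm}\label{bounded}
(1) A homotopy retract of a finite complex over $\R^n$ is homotopy finite.

(2) There is an isomorphism $w:L^n(\cC_n(\Lambda))\to W(\Lambda)$, natural in $\Lambda$.

(3) Two $n$-dimensional Poincar\'e complexes over $\R^n$ that coincide over a half-space $x_n\ge c$, or $x_n\le c$, have the same class.
\end{thm}
\begin{proof}
(1) The obstruction to splitting a homotopy idempotent of a finite complex lies in the reduced $K_0$ of the idempotent completion of $\cC_n(\Lambda)$. For $n\ge1$ this group is $K_{-n}(\Lambda)$~\cite{PW},\cite{R3}, which vanishes since $\Lambda$ is regular. For $n=0$ it vanishes since projective modules are free.

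(2), (3) Put $\cC=\cC_n(\Lambda)$. Let $\cC_+$ and $\cC_-$ consist of the modules supported in some half-space $x_n\ge c$, respectively $x_n\le c$. Their intersection $\cC^0$ is equivalent to $\cC_{n-1}(\Lambda)$. The sum of all translates of a module by $0,\pm1,\pm2,\dots$ in the direction of its half-space is an Eilenberg swindle that commutes with duality. So $\cC_\pm$ have trivial L-groups, and their idempotent completions have trivial $K_0$.

Let $(\cA,\cU)$ be $(\cC,\cC_-)$ or $(\cC_+,\cC^0)$, and let $\cA/\cU$ be the quotient by the morphisms that factor through $\cU$. The two quotients are equivalent. By~\cite[Proposition 3.9]{R2} there is an exact sequence of symmetric L-groups
$$
L^n(\cU')\to L^n(\cA)\to L^n(\cA,\cU)\to L^{n-1}(\cU')\to L^{n-1}(\cA).
$$
Here $\cU'$ denotes the finite complexes in $\cA$ that become contractible in $\cA/\cU$, and $L^n(\cA,\cU)$ is the cobordism group of finite symmetric complexes in $\cA$ that become Poincar\'e in $\cA/\cU$.

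The identity of a complex in $\cU'$ is homotopic to a map into a subcomplex lying in $\cU$. By the vanishing of $K_0$, such a complex is homotopy equivalent to one in $\cU$. Thus $L^*(\cU')=L^*(\cU)$.

A symmetric complex or a null-cobordism in $\cA/\cU$ is given by finitely many bounded maps, subject to finitely many identities that hold for large $x_n$. Let $r$ bound these maps and let $c$ be large. The identities hold exactly on the subcomplex whose degree $q$ part is the sum of the components with $v_n\ge c-qr$. Thus $L^n(\cA,\cU)=L^n(\cA/\cU)$.

We obtain natural isomorphisms
$$
L^n(\cC)\cong L^n(\cC/\cC_-)\cong L^n(\cC_+/\cC^0)\cong L^{n-1}(\cC_{n-1}(\Lambda)),
$$
and (2) follows by induction. If two Poincar\'e complexes coincide over $x_n\ge c$, their finite models are homotopy equivalent as symmetric complexes in $\cC/\cC_-$. So the first isomorphism gives (3). The other half-space is treated in the same way.
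\end{proof}

\section{The Poincar\'e complex of a proper map}

Let $X$ be an oriented $n$-cm over $R$ and let $f:X\to\R^n$ be proper. Put $A=C_c(X;R)$ and $A(U)=C_c(f^{-1}U;R)$ for open $U\subset\R^n$. Let $\pi_v$ be multiplication by the characteristic function of $f^{-1}(v+[0,1)^n)$. Then
$$
A=\bigoplus_{v\in\Z^n}\pi_vA,\qquad |\pi_vc|\subset|c|\cap f^{-1}(v+[0,1]^n).
$$
Since $\delta$ does not increase supports, $A$ is a complex over $\R^n$.

\begin{prop}\label{finite}
The complex $A$ is homotopy finite.
\end{prop}
\begin{proof}
{\em Step 1.} Let $\tau$ run over the closed cells of the unit cubical subdivision of $\R^n$. For $j\ge2$ let $U^j_\tau$ be the set of points at distance less than $j$ from every vertex of $\tau$. This set grows when $\tau$ is replaced by a face. So the cellular boundary and the augmentation define a double complex
$$
0\to\bigoplus_{\dim\tau=n}A(U^j_\tau)\to\dots\to\bigoplus_{\dim\tau=0}A(U^j_\tau)\to A\to0.
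$$
We regard it as a complex over $\R^n$ by placing the whole summand $A(U^j_\tau)$ at the least vertex of $\tau$.

For each $v\in\Z^n$ choose a contraction $h_v$ of the augmented cellular chain complex of $\R^n$ such that $h_v(1)=v$ and $h_v(\tau)$ is carried by the smallest box containing $\tau$ and $v$. Put
$$
h(c)=\sum_v\pi_vc\otimes v,\qquad h(c\otimes\tau)=\sum_v\pi_vc\otimes h_v(\tau).
$$
If $c\in A(U^j_\tau)$ and $x\in f(|\pi_vc|)$, then the open ball of radius $j$ about $x$ is a box containing $\tau$ and $v$. Hence $x\in U^j_{\tau'}$ for every cell $\tau'$ of $h_v(\tau)$. So $h$ is well defined, and it is a bounded contraction of the rows. The rows have finite length, so the graded commutator of $h$ with the total differential is the identity plus a nilpotent map. Therefore the total complex is contractible.

Let $T^j$ be the total complex with the last column $A$ omitted. We have shown that $T^j\to A$ is a homotopy equivalence. Hence so are the inclusions $T^j\to T^{j+1}$. They preserve the filtration by $\dim\tau$, whose $n+1$ quotients are the complexes $\bigoplus_{\dim\tau=i}A(U^j_\tau)[i]$.

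{\em Step 2.} We claim that $A(U^j_\tau)\to A(U^{j+2}_\tau)$ factors up to homotopy through a complex of finitely generated free $R$-modules in degrees $-1,\dots,n$.

A complex of free $R$-modules is homotopy equivalent to the sum of two-term free resolutions of its cohomology modules. Accordingly, a homotopy class of maps is a sum $\alpha=\alpha'+\alpha''$ of a Hom part and an Ext part. The map $\alpha'$ factors through a resolution of the image of $H^*(\alpha)$, and a composite of two Ext parts is zero. For the two inclusions $A(U^j_\tau)\xrightarrow{\alpha}A(U^{j+1}_\tau)\xrightarrow{\beta}A(U^{j+2}_\tau)$ we get $\beta\alpha=\beta'\alpha+\beta''\alpha'$. By (M1) and (M2), the images of $H^*(\alpha)$ and $H^*(\beta)$ are finitely generated and lie in degrees $0,\dots,n$. This proves the claim.

{\em Step 3.} Summing over $\tau$, we see that on each filtration quotient the map $T^j\to T^{j+2}$ factors up to homotopy through a finite complex over $\R^n$. Pass to the Verdier quotient of the homotopy category by the finite complexes. There $T^j\to T^{j+2}$ is zero on the filtration quotients, so its restriction to the $i$th filtration stage lifts to the $(i-1)$st. Hence the composite $T^2\to T^{2n+4}$ of $n+1$ such maps is zero, that is, it factors through a finite complex. Since it is a homotopy equivalence, $A$ is a homotopy retract of a finite complex. Now apply Theorem~\ref{bounded}(1).
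\end{proof}

The forms $\phi_i(a,b)=\int a\smile_ib$ are bounded, because they vanish on cochains with disjoint supports. They define an $n$-dimensional symmetric structure on $A$. Changing $\int$ by $\lambda\circ\delta$ changes $\phi$ by the homotopy $\theta_i(a,b)=\pm\lambda(a\smile_ib)$.

\begin{prop}\label{poincare}
The pair $(A,\phi)$ is a Poincar\'e complex.
\end{prop}
\begin{proof}
The dual $A^\vee$ is the complex of functionals with compact support. Let $E$ be the cone of $\phi_0:A\to A^\vee[-n]$. By (M4), applied to preimages of open balls, $E$ has the following property: for all $q$ and $s$ there is $r$ such that every $q$-cocycle lying over a ball of radius $s$ is the coboundary of a cochain lying over the concentric ball of radius $r$. This property is preserved by homotopy equivalences, and $E$ is homotopy finite by Proposition~\ref{finite}.

A finite complex with this property is contractible. Indeed, define a contraction $h$ on basis elements $e$ by descending induction on the degree, taking for $h(e)$ a nearby cochain whose coboundary is the cocycle $e-h\delta e$.
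\end{proof}

We define $\sigma(f)\in\Z$ to be the signature of $w(A,\phi)\in W(R)$. By naturality, it equals $w(A\otimes\C,\phi)\in W(\C)=\Z$, and it does not change when $R$ is enlarged.

\section{Parity of the signature}

For a complex $C$ over $\R^n$ put $C^{(0)}=\prod_vC_v$. Let $C^{(k)}\subset C^{(0)}$ be the subcomplex of elements on whose support the coordinates $v_1,\dots,v_k$ are bounded. Thus $C^{(n)}=C$. Bounded maps and homotopies extend to all $C^{(k)}$.

The complex $C^{(k-1)}$ is the sum of the two subcomplexes on which $v_k$ is bounded below, respectively above, and their intersection is $C^{(k)}$. The Mayer-Vietoris homomorphism $H^{k-1}(C^{(k-1)})\to H^k(C^{(k)})$ takes $c$ to $\delta(\epsilon_kc)$, where $\epsilon_k$ is the projection onto the components with $v_k\ge0$. Composing these homomorphisms we obtain
$$
\mu:H^0(C^{(0)})\to H^n(C),
$$
which is natural for bounded chain maps.

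\begin{thm}\label{parity}
Let $X$ be an oriented $n$-cm over $\Z_{(2)}$ and let $f:X\to\R^n$ be a proper map of odd degree. Then $\sigma(f)$ is odd.
\end{thm}
\begin{proof}
Suppose that $\sigma(f)$ is even. Then $w(A,\phi)$ is represented by a form of even rank, whose reduction is zero in $W(\F_2)$. By Theorem~\ref{bounded}(2), the Poincar\'e complex $B=A\otimes\F_2=C_c(X;\F_2)$ is null-cobordant. Take $\iota:D\to B$ and $\theta$ as in~(\ref{null}). For every cocycle $y\in D^n$, formulas (\ref{sq0}) and (\ref{d}) give
\begin{equation}\label{wu}
\int\iota y=\int\iota y\smile_n\iota y=(d\theta)_n(y,y)=2\theta_{n-1}(y,y)=0.
\end{equation}

Since $(D^\vee)^{(0)}=\Hom(D,\F_2)$, the sequence (\ref{null}) induces an exact sequence
$$
H^0(D^{(0)})\xrightarrow{\ \iota\ }H^0(B^{(0)})\longrightarrow\Hom(H^n(D),\F_2).
$$
The constant function $1$ is a cocycle in $B^{(0)}$. Its image on the right is the functional $y\mapsto\int\iota y$, which is zero by (\ref{wu}). Hence $1=\iota z$ for some $z\in H^0(D^{(0)})$. By naturality and (\ref{wu}) again,
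$$
\int\mu(1)=\int\iota\mu(z)=0.
$$

On the other hand, $\epsilon_k$ acts on $B^{(0)}$ as multiplication by the characteristic function of $f^{-1}\{x_k\ge0\}$, which we also denote by $\epsilon_k$. So $\mu(1)$ is represented by $\delta\epsilon_n\smile\dots\smile\delta\epsilon_1$. The coboundary of the characteristic function of $[0,\infty)$ generates $H^1_c(\R)$. Therefore $\mu(1)=f^*u$, and $\int\mu(1)$ is $\deg f$ mod $2$. This is a contradiction.
\end{proof}

\section{Signatures and characters}

In this section cohomology manifolds are taken over $\Q$, and $\Gamma$ is a totally disconnected compact abelian group, possibly trivial. Its character group $\widehat\Gamma$ is a torsion group.

\subsection{Splitting the signature}
Let $\Gamma$ act on an oriented $n$-cm $X$ preserving the orientation. Then $X=\varprojlim X/N$, where $N$ runs over the open subgroups of $\Gamma$. By continuity of \v Cech cohomology, the natural map
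$$
A'=\varinjlim C_c(X/N;\C)\longrightarrow C_c(X;\C)
$$
is a quasi-isomorphism. In particular, $\Gamma$ acts on cohomology with finite orbits. The transfer for the finite groups $\Gamma/N$ gives
\begin{equation}\label{transfer}
H^*_c(X/\Gamma;\Q)=H^*_c(X;\Q)^\Gamma.
\end{equation}
The same holds for every invariant open subset of $X$.

Let $f:X\to\R^n$ be proper and $\Gamma$-invariant. Then $A'$ is a complex over $\R^n$. Step 1 of Proposition~\ref{finite} uses only the projections $\pi_v$, so it applies to $A'$. On the filtration quotients of the complexes $T^j$, the map $A'\to A\otimes\C$ induces sums of quasi-isomorphisms of complexes of vector spaces, and these are homotopy equivalences. Hence $A'\to A\otimes\C$ is a homotopy equivalence over $\R^n$.

Pull $\int$ back to $A'$ and average it over $\Gamma$. This does not change the induced map on cohomology, so it changes the functional by some $\lambda\circ\delta$. Thus the forms $\phi_i(a,b)=\int a\smile_i\bar b$ make $A'$ a Poincar\'e complex with $\Gamma$-invariant structure, and $w(A',\phi)=\sigma(f)$.

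Every element of $A'$ is fixed by an open subgroup. So $A'$ is the direct sum of the eigencomplexes
$$
A'_\chi=\{c\mid\gamma^*c=\chi(\gamma)c\ \text{ for all }\gamma\in\Gamma\},\qquad\chi\in\widehat\Gamma.
$$
They are complexes over $\R^n$, and they are orthogonal for all $\phi_i$. For any subset $S\subset\widehat\Gamma$, the sum $A'_S=\bigoplus_{\chi\in S}A'_\chi$ is an orthogonal summand of $A'$. By Theorem~\ref{bounded}(1) it is a Poincar\'e complex. We put
$$
\sigma(f,S)=w(A'_S,\phi)\in\Z.
$$
This integer is finitely additive in $S$, it is additive under finite disjoint unions of $\Gamma$-spaces, and $\sigma(f,\widehat\Gamma)=\sigma(f)$.

\subsection{Maps to spheres}
Let $\Gamma$ act on an oriented $m$-cm $Y$, $m\ge1$, preserving the orientation. An invariant pointed map $g:Y^+\to S^m$ defines a proper map
$$
g\times1:g^{-1}(\R^m)\times\R\to\R^{m+1}.
$$
We put $s(g,S)=\sigma(g\times1,S)$ and $s(g)=\sigma(g\times1)$. These numbers depend only on the restriction of $g$ to $g^{-1}(\R^m)$, and $s(g)$ does not depend on the action. Let $d_k:S^m\to S^m$ denote a pointed map of degree $k\ge1$.

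\begin{prop}\label{homotopy}
The number $s(g,S)$ is unchanged by invariant pointed homotopies of $g$, and $s(d_kg,S)=k\,s(g,S)$.
\end{prop}
\begin{proof}
Let $F:Y^+\times\R\to S^m$ be such a homotopy, equal to $g_0$ for $t\le0$ and to $g_1$ for $t\ge1$. The map $\widetilde F(y,t)=(F(y,t),t)$ from the open set $F^{-1}(\R^m)\subset Y\times\R$ to $\R^{m+1}$ is proper and invariant. Use one invariant functional $\int$ on $Y\times\R$ for all its invariant open subsets. Then the complex $A'_S$ of $\widetilde F$ coincides with that of $g_0\times1$ over $t\le-2$, and with that of $g_1\times1$ over $t\ge2$. By Theorem~\ref{bounded}(3),
$$
s(g_0,S)=\sigma(\widetilde F,S)=s(g_1,S).
$$

For the second claim, choose $d_k$ so that $d_k^{-1}(\R^m)$ consists of $k$ disjoint open balls, each mapped onto $\R^m$ by an orientation preserving homeomorphism. By additivity, $s(d_kg,S)=\sum_is(c_ig,S)$, where $c_i$ equals $d_k$ on the $i$th ball and $\infty$ elsewhere. Each $c_i$ is homotopic to the identity.
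\end{proof}

\begin{prop}\label{local}
Suppose that $m$ is odd and $Y$ is connected. Let $U\subset Y$ be a nonempty invariant open set. Then for some $k\ge1$ the map $d_kg$ is homotopic, through invariant pointed maps, to a map $g'$ that equals $\infty$ outside $U$.
\end{prop}
\begin{proof}
By (M3), the map $H^m_c(U;\Q)\to H^m_c(Y;\Q)$ is onto. By (\ref{transfer}) and averaging, so is $H^m_c(U/\Gamma;\Q)\to H^m_c(Y/\Gamma;\Q)$.

Since $m$ is odd, the groups $\pi_i(S^m)$ are finite for $i\ne m$~\cite{Se}. Hence the reduced telescope $T$ of $S^m\xrightarrow{d_2}S^m\xrightarrow{d_3}\cdots$ is a $K(\Q,m)$. Therefore the composite $(Y/\Gamma)^+\to S^m\subset T$ is homotopic to a map that factors through $(U/\Gamma)^+$. By compactness, the homotopy lies in a finite part of $T$. Retract this part onto its last sphere.
\end{proof}

\begin{thm}\label{divisible}
Suppose that $m$ is odd, $Y$ is connected, and the action of $\Gamma$ is effective. If $s(g)\ne0$ for some invariant pointed map $g:Y^+\to S^m$, then $\Gamma$ is finite and its order divides $s(g)$.
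\end{thm}
\begin{proof}
We first show that
\begin{equation}\label{shift}
s(g,\psi S)=s(g,S)\qquad\text{for all }\psi\in\widehat\Gamma,\ S\subset\widehat\Gamma.
\end{equation}
The characters $\psi$ for which this holds for all $S$ form a subgroup. The stabilizers $\Gamma_y$ have trivial intersection, so by Pontryagin duality their annihilators generate $\widehat\Gamma$. Thus we may assume that $\psi$ is trivial on some $\Gamma_y$.

The finite group $\Gamma/\ker\psi$ acts freely on the orbit of the image of $y$ in $Y/\ker\psi$. Choose a neighborhood of this image with disjoint translates, and let $U\subset Y$ be the preimage of the union of the translates. On $U$ there is a locally constant, finitely valued function $e$ with $|e|=1$ and $e(\gamma x)=\psi(\gamma)e(x)$.

Take $k$ and $g'$ from Proposition~\ref{local}. On the complex $A'$ of $g'\times1$, multiplication by $e$ commutes with $\delta$ and with all $\pi_v$, preserves all $\phi_i$, and maps $A'_S$ isomorphically onto $A'_{\psi S}$. So by Proposition~\ref{homotopy},
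$$
k\,s(g,\psi S)=s(g',\psi S)=s(g',S)=k\,s(g,S),
$$
which proves (\ref{shift}).

Now let $E\subset\widehat\Gamma$ be a finite subgroup and let $S$ be a set of coset representatives. Then
$$
s(g)=\sum_{\psi\in E}s(g,\psi S)=|E|\,s(g,S).
$$
So the order of every finite subgroup of the torsion group $\widehat\Gamma$ divides $s(g)$, and the theorem follows.
\end{proof}

\section{Proof of the main theorem}

\subsection{A map with nonzero signature}
Hopf's theorem on maps to spheres is not available when the covering dimension is infinite. We map to a Thom space instead.

\begin{prop}\label{nonzero}
Let $X$ be a connected oriented $n$-cm over $\Z_{(2)}$. Then there are an odd $m>n$ and a pointed map $g:(X\times\R^{m-n})^+\to S^m$ with $\deg g\ne0$ and $s(g)\ne0$.
\end{prop}
\begin{proof}
By (M3) there is $\xi\in H^n_c(X;\Z)$ with $\int\xi$ odd. It is induced by a pointed map of $X^+$ to a finite complex. After localization at $2$, the spectrum $MSO$ is a graded Eilenberg-MacLane spectrum, and the Thom class $MSO\to H\Z$ has a section~\cite[Ch.~IV]{Ru}. So an odd multiple of some suspension of $\xi$ is the pull-back of the Thom class under a pointed map
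$$
t:(X\times\R^l)^+\to\mathrm{Th}(\eta).
$$
Here $\eta$ is the canonical bundle over the Grassmannian of oriented $(n+l)$-planes in $\R^m$, and we may take $m>n$ odd.

Let $V\subset X\times\R^l$ be the preimage of the total space of $\eta$. For $y\in V$ write $t(y)=(P(y),b(y))$ with $b(y)\in P(y)\subset\R^m$. Put
$$
Z=\{(y,z)\mid y\in V,\ z\in P(y)^\perp\},\qquad F(y,z)=b(y)+z\in\R^m.
$$
The space $Z$ is an oriented vector bundle over $V$, so it is an oriented $m$-cm over $\Z_{(2)}$. The map $F$ is proper, since $t|_V$ is proper, the Grassmannian is compact, and $b(y)\perp z$. The class $F^*u$ is the pull-back of the Thom class of the trivial bundle $\eta\oplus\eta^\perp$, which is the product of the Thom classes of $\eta$ and $\eta^\perp$. By the Thom isomorphism for $Z\to V$, the degree of $F$ is an odd multiple of $\int\xi$.

Hence $F$ has odd degree on some component $Z_0$ of $Z$. Let $g_0:Z_0^+\to S^m$ be the extension of $F|_{Z_0}$. By Theorem~\ref{parity}, applied to $Z_0\times\R$, the number $s(g_0)$ is odd.

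A local trivialization identifies some nonempty open set $U\subset Z_0$ with an open subset of $X\times\R^{m-n}$, preserving the orientation. By Propositions~\ref{local} and~\ref{homotopy} for the trivial group, there is a map $g':U^+\to S^m$ with $\deg g'=k\deg g_0\ne0$ and $s(g')=k\,s(g_0)\ne0$. Extend $g'$ by $\infty$ to $(X\times\R^{m-n})^+$.
\end{proof}

\subsection{Small subgroups}

\begin{proof}[Proof of Theorem~\ref{general}]
Let $G$ be a locally compact group acting effectively on the $n$-cm $X$.

We first reduce to the orientable case. The nonzero elements of the stalks of the rational orientation sheaf form a covering space of $X$, on which $G$ acts. This action is continuous. Indeed, a class in $H^n_c$ of a small open set is induced by a map to a finite complex, and close maps are homotopic, so all elements of $G$ near $1$ preserve a given local orientation near a given point. Hence the stabilizer of a component of the covering is an open subgroup of $G$, and it acts effectively on that component. The component is orientable and satisfies the hypothesis of the theorem. A group with an open Lie subgroup is a Lie group, so we may assume that $X$ is orientable over $\Q$.

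Choose a connected nonempty open set $X_0\subset X$ that is an oriented $n$-cm over $\Z_{(2)}$, and orient $X$ compatibly. Apply Proposition~\ref{nonzero} to $X_0$ and extend the resulting map by $\infty$. We obtain an odd $m$ and a pointed map
$$
g:Y^+\to S^m,\qquad Y=X\times\R^{m-n},
$$
with $\deg g\ne0$ and $s(g)\ne0$. The group $G$ acts effectively on $Y$ through the first factor, and the action extends continuously to $Y^+$. Regard $S^m$ as the Euclidean unit sphere in $\R^{m+1}$. Since $Y^+$ is compact, there is a neighborhood $O$ of $1$ in $G$ such that $\|g(\gamma y)-g(y)\|<1$ for all $\gamma\in O$ and $y\in Y^+$.

Let $\Gamma\subset O$ be a totally disconnected compact abelian subgroup. The average of $g(\gamma y)$ over $\Gamma$ with respect to Haar measure is at distance less than $1$ from $g(y)$. Its radial projection is an invariant pointed map $\bar g$ homotopic to $g$. Hence $s(\bar g)=s(g)$. Moreover, $\bar g^*u$ is a nonzero invariant element of $H^m_c(Y;\Q)\cong\Q$, so $\Gamma$ preserves the orientation. By Theorem~\ref{divisible},
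\begin{equation}\label{order}
|\Gamma|\le|s(g)|.
\end{equation}
This already excludes $G=A_p$, because $p^kA_p\subset O$ for large $k$.

In general, by the Gleason-Yamabe theorem~\cite{MZ}, there are an open subgroup $G'\subset G$ and a compact normal subgroup $K$ of $G'$ such that $K\subset O$ and $G'/K$ is a Lie group. It suffices to show that $K$ is finite.

Suppose that it is not. By Zelmanov's theorem~\cite{Z}, every infinite compact group contains an infinite abelian subgroup. Let $K_0\subset K$ be the closure of such a subgroup, and let $J\subset\widehat{K_0}$ be the free abelian group generated by a maximal linearly independent subset. The quotients $\widehat{K_0}/iJ$, $i\ge1$, are torsion groups. They are infinite if $J=0$, and have order at least $i$ otherwise. Their duals are totally disconnected compact abelian subgroups of $K$, and for large $i$ they violate (\ref{order}).
\end{proof}

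The hypothesis on $\Z_{(2)}$ was used only to find a map with nonzero signature. It holds for cohomology manifolds over every subring of $\Q$ that does not contain $1/2$. We have not been able to decide whether it can be dropped.

\begin{prob}
Is there a connected cohomology manifold over $\Q$ on which all the signatures $s(g)$ vanish? Can $A_p$ act effectively on such a space?
\end{prob}

\end{document}
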